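\documentclass[abstracton,paper=a4,fontsize=11pt,DIV=12]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\ID}{\mathbb D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Sedimentation of Non-Spherical Particles:\\ Derivation of the Koch--Shaqfeh Equation and of its Instability}

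\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study $N$ rigid, non-spherical particles of size $1/N$ that settle in a periodic Stokes fluid. The particles interact through the exact many-body flow and a hard core, and they are subject to a noise that may vanish as $N\to\infty$. We prove propagation of chaos in total variation towards the kinetic equation of Koch and Shaqfeh, with or without diffusion, for as long as this equation has a smooth solution. The translational diffusivity may be as small as $N^{-1/4}$, and the rotational one may be arbitrarily small. We also prove a central limit theorem. It shows that the density fluctuations of a well-mixed suspension of spheroids grow exponentially, at the rate predicted by Koch and Shaqfeh.
\end{abstract}

\section{Introduction}

Let $N$ identical rigid particles $B_i=X_i+RQ_iB$ be immersed in a viscous fluid that fills the torus $\IT=(\IR/\mathbb Z)^3$. Here $B$ is a reference shape, $R$ is the particle size, and
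\[
 Z_i=(X_i,Q_i)\in\cZ:=\IT\times SO(3)
\]
consists of the position and the orientation of the $i$-th particle. Each particle has weight $e/N$, where $e=-e_3$, and all inertia is neglected. Let $\mathcal V$ be the space of divergence free fields in $H^1(\IT)^3$ that have mean zero and are rigid motions in each $B_i$. The fluid velocity $u\in\mathcal V$ and the particle velocities $b_i=(V_i,\Omega_i)$ are determined by
\begin{equation}\label{eq:Stokes}
\begin{aligned}
 \int_\IT\nabla u:\nabla\varphi&=\frac1N\sum_i e\cdot\varphi(X_i)&&\text{for all }\varphi\in\mathcal V,\\
 u&=V_i+\Omega_i\times(x-X_i)&&\text{in }B_i.
\end{aligned}
\end{equation}
This is the Stokes problem with no-slip conditions, given forces and zero torques. A mean pressure gradient carries the total weight.

The particles move with these velocities. They also perform independent translational and rotational Brownian motions with diffusivities $\kappa$ and $\kappa'$, and two centers are reflected when their distance $r_{ij}=|X_i-X_j|$ reaches a fixed multiple $d$ of $R$ (cf.\ \cite{ST86}). The density $F_N$ of their joint law on $D=\{Z\in\cZ^N: r_{ij}>d\text{ for } i\ne j\}$ is thus defined by the Smoluchowski equation
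\begin{equation}\label{eq:FP}
 \partial_tF_N+\dv(bF_N-\ID\nabla F_N)=0\ \text{ in }D,\qquad (bF_N-\ID\nabla F_N)\cdot n=0\ \text{ on }\partial D.
\end{equation}
The matrix $\ID$ multiplies position components by $\kappa$ and orientation components by $\kappa'$.

Koch and Shaqfeh \cite{KS89} proposed a kinetic equation for a dilute suspension of this kind. They deduced from it that a uniform, isotropic suspension of spheroids is unstable, unlike a suspension of spheres. The resulting clusters were later seen in experiments \cite{HGMS96}, and the equation became the standard starting point for the theory of settling fibers \cite{GH11}. Variants with diffusion are studied in \cite{HT17}.

To our knowledge, this equation has not been derived from the motion of rigid particles, with or without diffusion. For spheres, the non-interacting regime was identified in \cite{JO04}, and the mean-field limit was proved in \cite{Hof18,Mec19,HS21}. These proofs propagate a lower bound on the particle distances. The closest result to ours is due to Mecherbet \cite{Mec20}. She obtains an equation of the same type for pairs of spheres, under the hypothesis that the dilution regime persists in time. Duerinckx \cite{Due23} treats non-spherical particles in a perturbative regime, where the effect of gravity is of the order of the volume fraction. Obstructions to mean-field models for orientations at that order are given in \cite{HMS24}. A different clustering instability, that of a horizontal lattice of spheres, is proved in \cite{Li26}.

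In this paper we derive the Koch--Shaqfeh equation from \eqref{eq:Stokes}, \eqref{eq:FP}, with no hypothesis on the particles at positive times. We then prove the predicted growth of density fluctuations for the particle system itself.

\subsection{Interactions between non-spherical particles}

Assume that $B=-B$. Alone in $\IR^3$, the body $B$ responds to a force $F$ by translating with a velocity $MF$. In a linear flow $y\mapsto\mathsf Ay$, it rotates with an angular velocity $J[\mathsf A]$. Put $J_Q[\mathsf A]=QJ[Q^T\mathsf AQ]$. Let $\Phi$ be the periodic Oseen tensor with mean zero, and let $\Psi=\Phi e$. For $z=(x,Q)$ define
\[
 b_0(z)=\Big(\frac1{NR}QMQ^Te,\,0\Big),\qquad K(z,x')=\big(\Psi(x-x'),\,J_Q[\nabla\Psi(x-x')]\big).
\]
For well separated particles one expects
\begin{equation}\label{eq:heuristic}
 b_i\approx b_0(Z_i)+\frac1N\sum_{j\ne i}K(Z_i,X_j).
\end{equation}
The two terms are comparable when $NR$ is of order one, which is the regime we consider.

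Since $b_0$ depends on $Q$, the orientation plays the role of a velocity variable. It is driven by the kernel $\nabla\Psi$, of size $|x|^{-2}$. Thus \eqref{eq:heuristic} is as singular as a three-dimensional Coulomb gas. Neighboring particles have relative speeds of order one, so they do not stay separated. A particle passing at distance $R$ turns its neighbor by an angle of order one, and at this distance \eqref{eq:heuristic} is no longer accurate.

For Newtonian particles with pair forces, milder singularities are treated in \cite{HJ15,BDJ24}. The inverse square law was reached only recently, for short times \cite{HL26}. Our system has no Liouville theorem: a strain aligns elongated particles, so the divergence of $K$ is itself of size $|x|^{-2}$ and has no sign. Moreover, the true velocities are not sums of pair terms.

\subsection{Formulation of the main results}

We show that the particles become independent as $N\to\infty$, with a common density $f(t,x,Q)$ that solves
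\begin{equation}\label{eq:KS}
\begin{aligned}
 &\partial_tf+\dv_x\big((\gamma^{-1}QMQ^Te+v)f\big)+\dv_Q\big(J_Q[\nabla v]f\big)=\kappa\Delta_xf+\kappa'\Delta_Qf,\\
 &-\Delta v+\nabla\pi=(\rho-1)e,\qquad \dv v=0,\qquad \int_\IT v=0,\qquad \rho=\int f\dd Q.
\end{aligned}
\end{equation}
Here $\gamma=NR$. For spheroids and $\kappa=\kappa'=0$, this is the equation of Koch and Shaqfeh. We obtain it whenever the microscopic diffusivities tend to zero and $\kappa\ge N^{-1/4}$. We also show that the fluctuations of order $N^{-1/2}$ are Gaussian and are governed by the linearization of \eqref{eq:KS}. The precise statements are Theorems \ref{th:main}--\ref{th:instability}.

Some noise and the hard core are essential to the proof. We do not treat the particle system with $\kappa=0$. Nor do we treat purely thermal noise with $\kappa'$ of order one, for which $\kappa$ would be of order $N^{-2}$. The hard core keeps the particle surfaces a fixed fraction of $R$ apart, so lubrication forces do not occur.

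\subsection{Interpretation of the kinetic equation}

A vertical layer with an excess of particles sinks and shears the fluid on both sides. The shear tilts the particles, and tilted particles drift sideways. For spheroids this drift points towards the layer, so the excess grows. Particles of different orientations drift apart, and this suppresses the effect at short wavelengths. Theorem \ref{th:instability} shows that the randomness of the initial positions and orientations is enough to start the process. It describes the linear stage, in which the fluctuations are still of order $N^{-1/2}$.

\subsection{Outline of the proof}

We compare $F_N$ with $\mu=f^{\otimes N}$, as in the relative entropy method of \cite{JW18}, but we use the norm of $F_N/\mu$ in $L^2(\mu)$. (Weighted $L^p$ norms of marginals are used in \cite{BJS22}.) Its growth rate is very large on configurations that contain dense clusters. We therefore add to \eqref{eq:FP} a strong absorption on a set $\cB_t$ of $\mu$-probability about $e^{-\Theta(t)}$. We show that the growth rate is then at most $C\Theta(t)$. If $\Theta$ increases at a large enough exponential rate, the squared norm stays below $2e^{\Theta(t)/2}$. By the Cauchy--Schwarz inequality, almost no mass is absorbed.

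The bound on the growth rate has three ingredients.

First, we estimate the error in \eqref{eq:heuristic} and its divergence. We use the method of reflections in the Hilbert space setting of \cite{HV18}, together with the observation from \cite{Hof18} that all corrections are dipoles when the forces are given. Our particles can be densely packed, so we invert the reflection operator by coercivity instead of summing a series.

Second, the singular rotation rate $\nabla\Psi(X_i-X_j)$ is a derivative in the position of the other particle $j$. Integrating by parts in $X_j$ lets the translational noise control it. This is why $\kappa'$ needs no lower bound.

Third, we need a Hardy and trace inequality on $D$ to control close pairs and contacts. As in Dyson's lemma \cite{Dys57}, we pay with the gradient to move a particle away from its neighbor along a ray. In a cluster, most particles are blocked. However, for most directions, the foremost particle of the cluster can escape.

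\subsection{Organization of the paper}

Section 2 contains the assumptions and the main theorems. In Section 3, we solve \eqref{eq:Stokes} and \eqref{eq:FP}. In Section 4, we justify \eqref{eq:heuristic}. In Section 5, we prove the Hardy and trace inequality, and in Section 6, we estimate the pair interaction. The main theorems are proved in Section 7. In Section 8, we collect the facts on \eqref{eq:KS} that we use.

\section{Assumptions on the particles and on the initial data}

We equip $\cZ$ with its uniform probability measure and identify tangent vectors to $SO(3)$ with angular velocities. We write $\partial_\alpha$, $1\le\alpha\le6$, for the derivatives along the three coordinate translations and the three coordinate rotations. Then $\dv w=\sum_\alpha\partial_\alpha w_\alpha$. For particle $i$ we write $\partial_{i\alpha}$.

\begin{enumerate}[label=\textbf{(A\arabic*)},ref=(A\arabic*)]
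\item\label{A1} The set $B=-B$ is a smooth convex body contained in the closed unit ball. We have $R=\gamma/N$ and $d=\nu R$, with fixed $\gamma>0$ and $\nu>2$.
\item\label{A2} The diffusivities satisfy $N^{-1/4}\le\kappa_N\le1$ and $0<\kappa_N'\le1$. For some $\kappa_*,\kappa_*'\ge0$,
\[
 \delta_N:=|\kappa_N-\kappa_*|+|\kappa_N'-\kappa_*'|\to0.
\]
\item\label{A3} The probability density $f_*$ is a smooth, positive solution of \eqref{eq:KS} on $[0,T]$, with diffusivities $\kappa_*,\kappa_*'$ and initial datum $f_0$. The law $F_N(0)$ is $f_0^{\otimes N}$ conditioned on $D$.
\end{enumerate}

Every smooth, positive probability density $f_0$ is admissible for some $T>0$, and $f_0=1$ is admissible for all $T$. Let $f_N$ be the solution of \eqref{eq:KS} with diffusivities $\kappa_N,\kappa_N'$ and datum $f_0$. For large $N$, it exists on $[0,T]$ by Proposition \ref{pro:PDE}.

The drift in \eqref{eq:KS} is $b_f(z)=b_0(z)+\int K(z,x')\rho(x')\dd x'$. The adjoint of the linearized equation is
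\begin{equation}\label{eq:dual}
\begin{aligned}
 &\partial_t\varphi+b_f\cdot\nabla\varphi+\dv(\ID\nabla\varphi)+\mathcal K\varphi=0,\\
 &\mathcal K\varphi(x')=\int_\cZ K(z,x')\cdot\nabla\varphi(z)f(z)\dd z.
\end{aligned}
\end{equation}

\begin{theorem}\label{th:main}
Assume \ref{A1}--\ref{A3}. There is a constant $C$ such that, for all large $N$ and all $1\le k\le N$, the $k$-particle marginal of $F_N$ satisfies
\[
 \sup_{t\le T}\big\|F_N^{(k)}(t)-f_*(t)^{\otimes k}\big\|_{L^1(\cZ^k)}\le C\sqrt k\,\big(N^{-7/16}+\delta_N\big).
\]
\end{theorem}

\begin{theorem}\label{th:CLT}
Assume \ref{A1}--\ref{A3}, and let $\varphi_T\in C^\infty(\cZ)$ be real. Let $\varphi$ solve \eqref{eq:dual} for $f_*$ and the limiting diffusivities $\ID_*$, with final datum $\varphi_T$. Then, under $F_N(T)$,
\[
 \frac1{\sqrt N}\sum_j\Big(\varphi_T(Z_j)-\int\varphi_Tf_N(T)\Big)
\]
converges in law to a centered Gaussian with variance
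\[
 \operatorname{Var}_{f_0}\varphi(0)+2\int_0^T\!\!\int_\cZ\nabla\varphi\cdot\ID_*\nabla\varphi\,f_*.
\]
\end{theorem}

Now let $B$ be a spheroid with axis $e_3$ that is not a ball, and put $p=Qe_3$. We recall some classical facts \cite{Jef22,KK91}. One has $M=\operatorname{diag}(M_\perp,M_\perp,M_\parallel)$. In a flow whose gradient has symmetric part $\mathsf E$ and antisymmetric part $\mathsf W$, the axis obeys
\begin{equation}\label{eq:Jeffery}
 \dot p=\mathsf Wp+\beta_0\big(\mathsf Ep-(p\cdot\mathsf Ep)p\big).
\end{equation}
The constants $\beta_0$ and $M_\parallel-M_\perp$ are both positive for prolate spheroids and both negative for oblate ones.

\begin{theorem}\label{th:instability}
Assume \ref{A1}--\ref{A3} for such a spheroid, with $f_0=1$ and $\kappa_*=\kappa_*'=0$. Let $\mathbf k\in2\pi\mathbb Z^3$ satisfy
\[
 \mathbf k\cdot e=0,\qquad 0<|\mathbf k|^2<\frac{3\beta_0\gamma}{M_\parallel-M_\perp}.
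\]
For every $T>0$, under $F_N(T)$, the density mode $N^{-1/2}\sum_j\exp(i\mathbf k\cdot X_j)$ converges in law to a centered circular complex Gaussian. Its variance $S(T)$ satisfies
\[
 \lim_{T\to\infty}\exp(-2\lambda T)\,S(T)\in(0,\infty).
\]
Here $\lambda$ is the unique positive root of
\begin{equation}\label{eq:dispersion}
 \mathcal D(\lambda):=\frac{3\beta_0c}{|\mathbf k|}\int_{\mathbb S^2}\frac{\varsigma^2}{\lambda^2+c^2\varsigma^2}\dd p=1,
\end{equation}
where $c=(M_\parallel-M_\perp)|\mathbf k|/\gamma$, $\varsigma(p)=(p\cdot e)(p\cdot\mathbf k)/|\mathbf k|$, and $\mathrm dp$ has total mass one.
\end{theorem}

\begin{notation}
In Sections 3--7, $N$ is large and we write $f,\kappa,\kappa'$ for $f_N,\kappa_N,\kappa_N'$. We set $\mu=f^{\otimes N}$. By Proposition \ref{pro:PDE}, there is a constant $A$ such that $f\ge A^{-1}$ and $\|f(t)\|_{C^2}\le A$. Constants $C$, and those implied by $\lesssim$, depend only on $A,B,\gamma,\nu$, and in Section 7 also on $T$. We write $a\la a'$ if $a\le C(\log N)^Ca'$.
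\end{notation}

\section{Well-posedness of the dynamics}

In this section and the next, we use the variable $y=x/R$ and give each particle the weight $e$. This multiplies translational velocities by $\gamma$ and angular velocities by $\gamma R$. The centers are $y_i=X_i/R$, and the Green function is $\Phi_R(y)=R\Phi(Ry)$. Define
\[
 \eps_{ij}=R/r_{ij}\quad(i\ne j),\qquad \eps_{ii}=R,\qquad a_i=\sum_j\eps_{ij}^2 .
\]
Note that $R\le\eps_{ij}\le1$.

Let $H$ be the dual of the space of divergence free fields in $H^1(B)^3$. Its elements are force densities on $B$. Every such field has a divergence free extension that is supported in the ball of radius $\nu/2$ and has comparable $H^1$ norm \cite[Section III.3]{Gal11}. Let $S\zeta$ be the Stokes flow in $\IR^3$ generated by $\zeta\in H$. By the extension property, $(\zeta,\zeta'):=\langle\zeta,S\zeta'\rangle$ is a scalar product that induces an equivalent norm on $H$.

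Let $H_0\subset H$ be the space of \emph{dipoles}, that is, of densities that vanish on rigid motions. Its orthogonal complement consists of those $\sigma$ for which $S\sigma$ is rigid in $B$. It is parametrized by force and torque. Let $\sigma_{\rm tr}(F)\in H_0^\perp$ have force $F$ and no torque, and let $\sigma_{\rm rot}(\omega)\in H_0^\perp$ have torque $\omega$ and no force. The map $\varphi\mapsto\varphi(-\,\cdot)$ fixes translations and reverses rotations. Since $B=-B$, it follows that
\begin{equation}\label{eq:parity}
 \sigma_{\rm tr}\text{ vanishes on odd fields},\qquad \sigma_{\rm rot}\text{ vanishes on even fields}.
\end{equation}
In particular $\sigma_{\rm tr}\perp\sigma_{\rm rot}$. Moreover,
\begin{equation}\label{eq:MJ}
 (\sigma_{\rm tr}(F'),\sigma_{\rm tr}(F))=F'\cdot MF,\qquad \langle\sigma_{\rm rot}(\omega),\mathsf Ay\rangle=\omega\cdot J[\mathsf A].
\end{equation}
For the second identity, choose $\zeta\in H_0$ such that $\mathsf Ay+S\zeta$ is rigid in $B$, and pair this field with $\sigma_{\rm rot}(\omega)$.

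We transport densities to particle $i$ by $\langle\cT_i\zeta,\varphi\rangle=\langle\zeta,Q_i^T\varphi(y_i+Q_i\,\cdot)\rangle$. Define bilinear forms $\cR_{ij}$ on $H$ by
\[
 \langle\cT_i\zeta,\Phi_R*\cT_j\zeta'\rangle=\delta_{ij}(\zeta,\zeta')+\cR_{ij}(\zeta,\zeta').
\]
The form $\cR_{ij}$ has the smooth kernel
\begin{equation}\label{eq:kernel}
 Q_i^T\,\Phi_R(y_i-y_j+Q_iy-Q_jy')\,Q_j,\qquad y,y'\in B,
\end{equation}
where the Oseen tensor of $\IR^3$ is subtracted from $\Phi_R$ if $i=j$. Since $\nu>2$, its derivatives of order $k$ in $y,y',y_i,y_j$ are $O(\eps_{ij}^{k+1})$. Differentiation in $Q_i$ or $Q_j$ preserves these bounds. Consequently, $\cR_{ij}$ is $O(\eps_{ij})$ and gains a factor $\eps_{ij}$ for each argument that vanishes on constants. The same is true for its derivatives with respect to the configuration.

Let $\cR$ be the operator on $H_0^N$ given by these forms. Put $\sigma_j=\sigma_{\rm tr}(Q_j^Te)$, and define $\mathsf s\in H_0^N$ by $(\mathsf s_i,\cdot)=\sum_j\cR_{ij}(\cdot,\sigma_j)$.

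\begin{lemma}\label{lem:representation}
On $D$ we have $\|(1+\cR)^{-1}\|\le C$. The rescaled solution of \eqref{eq:Stokes} is
\[
 u=\Phi_R*\sum_j\cT_j(\sigma_j+\zeta_j),\qquad \zeta=-(1+\cR)^{-1}\mathsf s .
\]
\end{lemma}

\begin{proof}
For $\zeta\in H_0^N$, the quantity $(\zeta,(1+\cR)\zeta)$ is the Dirichlet energy of $\Phi_R*\sum_j\cT_j\zeta_j$. Extend each field $S\zeta_j|_B$ as above and transport it to particle $j$. These extensions have disjoint supports and mean zero. Testing with their sum shows that the energy is at least $C^{-1}\|\zeta\|^2$.

The stated field $u$ has the correct forces and torques. It is rigid in particle $i$ if and only if it is annihilated by $\cT_iH_0$. These conditions form the system $(1+\cR)\zeta=-\mathsf s$.
\end{proof}

The Neumann series for $(1+\cR)^{-1}$ is the method of reflections. The lemma shows that $b$ is smooth and bounded on $D$ for fixed $N$. Hence, by Lions' theorem, \eqref{eq:FP} has a unique weak solution in $L^2(0,T;H^1(D))\cap C([0,T];L^2(D))$. The test functions range over $H^1(D)$, and no regularity of $\partial D$ is needed. The solution is nonnegative, symmetric in the particles, and has mass one.

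\section{Approximation of the particle velocities}

\begin{proposition}\label{pro:velocities}
Let $q_i=b_i-b_0(Z_i)-N^{-1}\sum_{j\ne i}K(Z_i,X_j)$. On $D$,
\begin{align}
 1+\sum_{i,\alpha}\big(|q_{i\alpha}|+|\partial_{i\alpha}q_{i\alpha}|\big)&\lesssim\cS:=N\log N\sum_ia_i^2,\label{eq:q}\\
 |V_i|&\lesssim1+\sum_j\eps_{ij}+\Big(\sum_ja_j^2\Big)^{1/2}.\label{eq:V}
\end{align}
\end{proposition}

\begin{proof}
Since $a_i\ge NR^2$, we have $\cS\gtrsim1$. Let $\tau_{i\alpha}=\sigma_{\rm tr}(Q_i^Te_\alpha)$ and $\tau_{i,\alpha+3}=\sigma_{\rm rot}(Q_i^Te_\alpha)$ for $\alpha\le3$. The rescaled velocity components are
\begin{equation}\label{eq:w}
 \langle\cT_i\tau_{i\alpha},u\rangle=(\tau_{i\alpha},\sigma_i)+\sum_j\cR_{ij}(\tau_{i\alpha},\sigma_j)+(\mathsf t^{i\alpha},\zeta),
\end{equation}
where $\mathsf t^{i\alpha}\in H_0^N$ is given by $(\mathsf t^{i\alpha}_j,\cdot)=\cR_{ij}(\tau_{i\alpha},\cdot)$. Let $\partial'$ be $\partial_{i\alpha}$ in the rescaled variables. Returning to the original variables costs a factor $O(1)$ for the translational components. It costs $O(N)$ for the rotational components and for all differentiated terms. By \eqref{eq:MJ}, the first term of \eqref{eq:w} gives $b_0$.

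\emph{Pair terms.} For $j\ne i$, expand \eqref{eq:kernel} around $y=y'=0$ and use \eqref{eq:parity}.

If $\alpha\le3$, the constant term gives $\Psi/N$ and the linear terms vanish. The error is $O(\eps_{ij}^3)$, and its derivative $\partial'$ is $O(\eps_{ij}^4)$.

If $\alpha>3$, the only surviving term of degree at most two is linear in $y$ and constant in $y'$. By \eqref{eq:MJ}, it gives $J_{Q_i}[\nabla\Psi]/N$. The error and its derivative are $O(\eps_{ij}^4)$.

As $\eps_{ij}^3\lesssim N\eps_{ij}^4$, these errors contribute at most $CN\sum_{i,j}\eps_{ij}^4\lesssim\cS$. The term $j=i$ is $O(R)$ and independent of $y_i$ if $\alpha\le3$. If $\alpha>3$, it is $O(R^2)$ together with its derivative. These terms contribute $O(1)$ in total.

\emph{Dipole terms.} The kernel bounds and Lemma \ref{lem:representation} give
\[
 \|\mathsf t_j^{i\alpha}\|+\|\partial'\mathsf t_j^{i\alpha}\|\lesssim\eps_{ij}^2,\qquad
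 \|\mathsf s_i\|+\|\partial'\mathsf s\|\lesssim a_i,\qquad \|\zeta\|^2\lesssim\sum_ja_j^2.
\]
Hence
\[
 \sum_{i,\alpha}\big(|(\mathsf t^{i\alpha},\zeta)|+|(\partial'\mathsf t^{i\alpha},\zeta)|\big)\lesssim\sum_ja_j\|\zeta_j\|\lesssim\sum_ja_j^2.
\]
It remains to treat $\partial'\zeta=-(1+\cR)^{-1}(\partial'\mathsf s+(\partial'\cR)\zeta)$. The matrix $\partial'\cR$ has nonzero entries only in row $i$ and column $i$, and they are $O(\eps_{ij}^3)$. Since the centers are $d$-separated, $\sum_j\eps_{ij}^3\lesssim\log N$. Schur's test yields
\[
 \sum_{i,\alpha}\|(\partial'\cR)\zeta\|^2\lesssim\sum_i\Big(\sum_j\eps_{ij}^3\|\zeta_j\|\Big)^2+\sum_{i,j}\eps_{ij}^6\|\zeta_i\|^2\lesssim(\log N)^2\|\zeta\|^2.
\]
As $\|\mathsf t^{i\alpha}\|\lesssim a_i$, we obtain $\sum_{i,\alpha}|(\mathsf t^{i\alpha},\partial'\zeta)|\lesssim\log N\sum_ia_i^2$. This proves \eqref{eq:q}.

Finally, $\|\mathsf t^{i\alpha}\|^2\lesssim\sum_j\eps_{ij}^4\lesssim1$. Thus \eqref{eq:V} follows from \eqref{eq:w}.
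\end{proof}

\section{Estimates for close particles}

In this section and the next, the time is fixed. We use the scales
\[
 \theta=N^{1/8},\qquad m=\theta\log N,\qquad s=c_0(m/N)^{1/3},\qquad L=md\log N,
\]
where $c_0>0$ is a small constant depending on $A$. Up to logarithms, $d$, $L$ and $s$ are of order $\theta^{-8}$, $\theta^{-7}$ and $\theta^{-7/3}$. Moreover, $m/s^3\lesssim N$ and $\kappa\ge\theta^{-2}$. We fix a smooth function $\vartheta\colon[0,\infty)\to[0,1]$ that equals one on $[0,1]$ and vanishes on $[2,\infty)$.

\begin{definition}
Let $\cG\subset\cZ^N$ be the set of configurations with the following properties.
\begin{enumerate}[label=(\roman*)]
\item No ball of radius $10s$ contains more than $m$ centers.
\item At most $m$ centers have another center within distance $2N^{-2/3}$.
\end{enumerate}
Define $\cG'\supset\cG$ in the same way, with the distances $9s$ and $N^{-2/3}$. Let
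\[
 \chi=\max\{0,\,1-\operatorname{dist}(\cdot,\cG)/d\},
\]
where the distance is measured by $\max_i|X_i-X_i'|$. Finally, let
\[
 P=N\sum_{i\ne j,\ r_{ij}<2s}\eps_{ij}^3.
\]
\end{definition}

We have $\chi=1$ on $\cG$ and $|\nabla\chi|\le1/d$. A neighborhood of the support of $\chi$ is contained in $\cG'$.

\begin{lemma}\label{lem:good}
We have $\mu(\cG^c)\le Ne^{-m}$. On $D\cap\cG'$,
\[
 \sum_j\eps_{ij}\la\theta^{2/3},\qquad |V_i|\la\theta^{5/6},\qquad \cS\la1+\theta^{2/3}P.
\]
\end{lemma}

\begin{proof}
Every ball of radius $10s$ lies in one of $Cs^{-3}\le N/2$ fixed balls of radius $11s$. For small $c_0$, each of these contains on average at most $m/e^2$ centers. It therefore contains more than $m$ centers with probability at most $e^{-m}$.

Call $j$ marked if $r_{ij}\le4N^{-2/3}$ for some $i<j$. An unmarked center that is counted in (ii) has a marked neighbor within $2N^{-2/3}$, and no two unmarked centers share such a neighbor. So if (ii) fails, at least $k=\lceil m/2\rceil$ indices are marked. This has probability at most $\binom Nk(C/N)^k\le e^{-m}$.

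Now consider a configuration in $D\cap\cG'$. Comparison with an integral shows that the indices $j$ with $r_{ij}\ge2s$ contribute $O(1)$ to $\sum_j\eps_{ij}$ and $O(1/N)$ to $a_i$. There are at most $m$ other centers, and they are $d$-separated. They contribute $O(m^{2/3})$ and $O(m^{1/3})$, respectively. This gives the first bound. The third follows from $(\sum\eps^2)^2\le\sum\eps\sum\eps^3$.

For all but $m$ indices $i$, property (ii) gives $a_i\lesssim mN^{-2/3}$. Hence
\[
 \sum_ia_i^2\lesssim m^{5/3}+m^2N^{-1/3}\la\theta^{5/3},
\]
and the second bound follows from \eqref{eq:V}.
\end{proof}

We write $\|g\|$ for the norm of $L^2(D,\mu)$ and $\|g\|_E$ for the norm of $L^2(D\cap E,\mu)$. The next inequality is the main geometric estimate. Its essential feature is that no power of $\theta$ is lost in front of $\|g\|^2$.

\begin{proposition}\label{pro:Hardy}
The boundary of $D$ is Lipschitz near the support of $\chi$. For all $g\in H^1(D)$,
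\[
 \int_{D\cap\cG'}Pg^2\mu+\int_{\partial D}\chi g^2\mu\ \la\ \theta^{-3}\|\nabla_Xg\|^2+\|g\|^2+N^C\|g\|_{\cG^c}^2 .
\]
\end{proposition}

\begin{proof}
Write $[\![G]\!]=\int_{D\cap\cG'}Gg^2\mu$ and $I=\|\nabla_Xg\|^2$. The letter $\mathsf b$ stands for a term $N^C\|g\|^2_{\cG^c}$. Let $n(\varrho)$ be the number of ordered pairs $j\ne k$ with $r_{jk}<\varrho$.

\emph{Step 1. Moving one particle.} Call $\omega\in\mathbb S^2$ free for $j$ if the configuration stays in $D$ when $X_j$ is replaced by $X_j+\tau\omega$, $0\le\tau\le s$. Let $p_j$ be the fraction of free directions. Let $j\ne k$ and $d\le\varrho\le2s$, and let $w\ge0$ be independent of $X_j$. We claim that
\begin{equation}\label{eq:escape}
 \int_Dw\,p_j\one_{r_{jk}<\varrho}\,g^2\mu\lesssim\int_Dw\,\one_{r_{jk}<3s}\Big(\varrho^2|\nabla_{X_j}g|^2+\frac{\varrho^3}{s^3}g^2\Big)\mu .
\end{equation}
Fix all variables except $x=X_j$. For almost every $x$ and free $\omega$, and for $t\le s$, the Cauchy--Schwarz inequality gives
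\[
 g(x)^2\le2g(x+t\omega)^2+\frac2\varrho\int_0^s(\varrho+\tau)^2|\nabla g(x+\tau\omega)|^2\dd\tau .
\]
Average over $t\in[s/2,s]$, and integrate over the free $\omega$ and over $|x-X_k|<\varrho$. Pass from polar coordinates to $x'=x+\tau\omega$, and note that
\[
 \int_{|x-X_k|<\varrho}\frac{(\varrho+|x-x'|)^2}{|x-x'|^2}\dd x\lesssim\varrho^3\qquad\text{for all }x'.
\]
Moving one particle changes $\mu$ by a bounded factor. This proves \eqref{eq:escape}.

Let $w_j$ be the indicator of the event that the centers other than $X_j$ satisfy property (i) of $\cG'$. Then $w_j=1$ on $\cG'$, and $w_j\sum_{k\ne j}\one_{r_{jk}<3s}\le m$ everywhere. Summing \eqref{eq:escape} with $w=w_j$ gives
\begin{equation}\label{eq:free}
 \sum_{j\ne k}[\![p_j\one_{r_{jk}<\varrho}]\!]\lesssim m\varrho^2I+N^2\varrho^3\|g\|^2.
\end{equation}

\emph{Step 2. Clusters.} A cluster is a connected component of the graph that joins $j$ and $k$ when $r_{jk}<L$. On $\cG'$, a cluster has at most $m$ members, since $mL<s$. For a given $j$, the particles outside its cluster block at most a fraction $Cm(d/L)^2=o(1/m)$ of the directions. Thus $p_j\ge1/4$ if the cluster of $j$ has at most two members.

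In any cluster, a member that maximizes $X_j\cdot\omega$ is not blocked in the direction $\omega$ by the other members. Hence the sum of the $p_j$ over a cluster is at least $1/2$.

Let $n_3$ be the number of clusters with three or more members. By \eqref{eq:free},
\begin{equation}\label{eq:n}
 [\![n(\varrho)]\!]\lesssim m\varrho^2I+N^2\varrho^3\|g\|^2+m^2[\![n_3]\!].
\end{equation}
Let $w_{jk}$ be the product of $w_j$ and the indicator that $r_{kl}<2L$ for some $l\notin\{j,k\}$. It does not depend on $X_j$. On $\cG'$, every member $j$ of a cluster counted by $n_3$ has a neighbor $k$ with $r_{jk}<L$ and $w_{jk}=1$. Therefore
\[
 n_3\le2\sum_{j\ne k}w_{jk}\,p_j\one_{r_{jk}<L},\qquad \sum_{j\ne k}w_{jk}\one_{r_{jk}<3s}\le m\,n(2L)\qquad\text{on }D\cap\cG'.
\]
Now \eqref{eq:escape} and \eqref{eq:n} give
\begin{align*}
 [\![n_3]\!]&\lesssim mL^2I+NL^3[\![n(2L)]\!]+\mathsf b\\
 &\la\theta^{-13}I+\theta^{-18}\|g\|^2+\theta^{-11}[\![n_3]\!]+\mathsf b.
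\end{align*}
We absorb the term with $n_3$ and insert the result into \eqref{eq:n}. For $d\le\varrho\le2s$, this yields
\begin{equation}\label{eq:pairs}
 [\![n(\varrho)+m^2n_3]\!]\la(\theta\varrho^2+\theta^{-11})I+N^2\varrho^3\|g\|^2+\mathsf b.
\end{equation}
We have $P\lesssim N\sum_\varrho(R/\varrho)^3n(\varrho)$, where the sum is over the radii $\varrho=2^{1-k}s\ge d$, $k\ge0$. The bound for $[\![P]\!]$ follows.

\emph{Step 3. The boundary.} We use a vector field of Morawetz type that opens all contacts at once. Define
\[
 Y_i=\sum_{k\ne i}c_k\,\mathsf n(X_i-X_k),\qquad \mathsf n(x)=\vartheta\Big(\frac{|x|}s\Big)\frac x{|x|},\qquad c_k=\sum_{l\ne k}\vartheta\Big(\frac{r_{kl}}d\Big).
\]
On $\overline D$ we have $c_k\lesssim1$ and $\sum_kc_k\le n(2d)$.

Suppose that $r_{ij}=d$ at a point of $\overline D\cap\cG'$, and consider the derivative of $r_{ij}$ along $Y$. The terms $k=i,j$ contribute $c_i+c_j\ge2$. The terms with $r_{ik},r_{jk}\le s$ are nonnegative, because $x/|x|$ is the gradient of a convex function. There are at most $m$ other nonzero terms, each of size $O(d/s)$. So the derivative is at least one, for every touching pair. It follows that $\partial D$ is locally a Lipschitz graph, and that the inner normal component of $Y$ is at least $1/\sqrt2$.

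On $D\cap\cG'$ we have $|Y_i|\lesssim m$ and $\sum_i|Y_i|\lesssim m\,n(2d)$. The sum $\sum_{i\ne k}|\dv\mathsf n(X_i-X_k)|$ is always $O(m/d)$. It is $O(1/d+m/L)=O(N)$ if the cluster of $k$ has at most two members. The derivatives of the $c_k$ contribute $O(n(2d)/d)$ to $\dv_XY$. Altogether,
\[
 |\dv_XY|+\sum_i|Y_i|+\theta^3|Y|^2\lesssim N\big(n(2d)+m^2n_3\big).
\]
Apply the divergence theorem to $\chi g^2\mu Y$, and use $2|g||\nabla_Xg||Y|\le\theta^{-3}|\nabla_Xg|^2+\theta^3|Y|^2g^2$. We obtain
\[
 \int_{\partial D}\chi g^2\mu\lesssim\theta^{-3}I+N[\![n(2d)+m^2n_3]\!]+\mathsf b,
\]
and \eqref{eq:pairs} finishes the proof.
\end{proof}

\section{Estimates for the pair interaction}

For a kernel $\Gamma(z,z')$, let $\Gamma^c$ be the kernel obtained by subtracting the $f$-average first in $z$ and then in $z'$. Put
\[
 U[\Gamma]=\frac1N\sum_{i\ne j}\Gamma^c(Z_i,Z_j),\qquad r=|x-x'|.
\]
Throughout this section, $\Theta\in[\theta,m]$ is a parameter. No constant depends on it.

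\begin{lemma}\label{lem:tail}
Assume $|\Gamma|\lesssim(r+\theta^{-1})^{-2}+\min\{r^{-1},\theta^4\}$. Then $\mu(|U[\Gamma]|>C\Theta)\le Ce^{-\Theta}$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is symmetric. The exponential inequality for canonical $U$-statistics of order two \cite{GLZ00,HRB03} states that, with probability at least $1-Ce^{-\Theta}$,
\[
 N|U[\Gamma]|\lesssim N\|\Gamma^c\|_2\,\Theta^{1/2}+N\|\Gamma^c\|_{\rm op}\,\Theta+\sqrt N\sup_z\|\Gamma^c(z,\cdot)\|_2\,\Theta^{3/2}+\|\Gamma^c\|_\infty\Theta^2.
\]
Here the norms refer to $f$, and $\|\cdot\|_{\rm op}$ is the norm of the integral operator on $L^2(f)$. In our case, both $L^2$ norms are $O(\theta^{1/2})$, the operator norm is $O(1)$ by Schur's test, and the supremum is $O(\theta^4)$. Each term is therefore $O(N\Theta)$.
\end{proof}

The kernels that occur in our problem have the form
\begin{equation}\label{eq:W}
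 W(z,z')=\alpha(z)\cdot\Psi(x-x')+\beta(z):\nabla\Psi(x-x'),\qquad |\alpha|+|\beta|\lesssim1,
\end{equation}
where $\beta:\nabla\Psi=\sum_{k,l}\beta_{kl}\partial_l\Psi_k$. They are too singular for Lemma \ref{lem:tail}. We therefore write their singular part as a divergence.

\begin{lemma}\label{lem:split}
For $W$ as in \eqref{eq:W}, there is a set $\cB\supset\cG^c$, symmetric in the particles, with $\mu(\cB)\le2Ne^{-\Theta}$, and there is a decomposition
\[
 U[W]=U_0-\mu^{-1}\dv_X(\mu Y)
\]
with the following properties. On $D$, we have $|Y_j|\lesssim1+\sum_i\eps_{ij}$ and $|U_0|+|\dv_XY|\le N^C$. On $D\setminus\cB$,
\[
 |U_0|+\theta^2|Y|^2\lesssim\Theta+\theta^{5/6}P.
\]
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_1+\Psi_2+\Psi_3$, where $\Psi_3=\vartheta(|x|/s)\Psi$ and $\Psi_2+\Psi_3=\vartheta(\theta|x|)\Psi$. Let $\Upsilon_k(z,x')=\beta(z)^T\Psi_k(x-x')$ and $\Upsilon=\Upsilon_2+\Upsilon_3$. Then
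\[
 W=\Gamma-\frac{\dv_{x'}(f(z')\Upsilon)}{f(z')},\qquad \Gamma=\alpha\cdot\Psi+\beta:\nabla\Psi_1+\Upsilon\cdot\nabla_x\log f(z').
\]
The divergence term has $f$-average zero in $z'$. Let $\Upsilon^\circ$ be $\Upsilon$ minus its $f$-average in $z$. The decomposition holds with
\[
 U_0=U[\Gamma],\qquad Y_j=\frac1N\sum_{i\ne j}\Upsilon^\circ(Z_i,X_j).
\]
The bounds on all of $D$ follow from $|\nabla^k\Psi(x)|\lesssim|x|^{-k-1}$.

We have $|\Gamma|\lesssim r^{-1}+(r+\theta^{-1})^{-2}$. Thus Lemma \ref{lem:tail} applies to $\Gamma\one_{r>\theta^{-4}}$, and we include its exceptional set in $\cB$. The rest of $\Gamma$ has averages $O(1/N)$. Moreover, $\eps_{ij}\lesssim N\eps_{ij}^3$ when $r_{ij}\le\theta^{-4}$. So the rest contributes $O(1+P)$ to $U_0$.

To estimate $Y$, put $v=N^{-1}\sum_i\Upsilon_2^\circ(Z_i,\cdot)$. The average of $\Upsilon_3$ is $O(s^2)$, and the term $i=j$ in $v(X_j)$ is smaller. Hence
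\[
 |Y_j|\lesssim|v(X_j)|+s^2+\sum_{i\ne j,\ r_{ij}<2s}\eps_{ij}.
\]
On $\cG$, the last two terms contribute to $\theta^2|Y|^2$ at most a constant times
\[
 \theta^2Ns^4+\theta^2m\sum_{i\neq j,\ r_{ij}<2s}\eps_{ij}^2\ \lesssim\ \theta^2Ns^4+\theta^2ms\,P\ \la\ \theta^{2/3}(1+P).
\]
For the first term, consider the Hilbert norm $\|v\|_*^2=\|v\|_{L^2(\IT)}^2+s^4\|\nabla^2v\|_{L^2(\IT)}^2$. Let
\[
 \Gamma_*(z,z')=\theta^2\big(\Upsilon_2(z,\cdot),\Upsilon_2(z',\cdot)\big)_*.
\]
The Sobolev inequality on cubes of side comparable to $s$ gives, on $\cG$,
\[
 \theta^2\sum_j|v(X_j)|^2\lesssim\theta^2\frac m{s^3}\|v\|_*^2\lesssim\theta^2N\|v\|_*^2=U[\Gamma_*]+\frac1N\sum_i\Gamma_*^c(Z_i,Z_i).
\]
Since $\|\Psi_2\|_*^2\lesssim\theta^{-1}$, we have $|\Gamma_*|\lesssim\theta\one_{r<4/\theta}$. The diagonal sum is thus $O(\theta)$, and Lemma \ref{lem:tail} applies to $\Gamma_*$. We let $\cB$ be the union of $\cG^c$ and the two exceptional sets.
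\end{proof}

We say that $G\in W^{1,1}(D;\mathbb C)$ is \emph{dominated} by a nonnegative $g\in H^1(D)$ if
\[
 |G|\le g^2,\qquad |\nabla_XG|\le2g|\nabla_Xg|+Ag^2.
\]

\begin{proposition}\label{pro:key}
Let $W$ and $\cB$ be as in Lemma \ref{lem:split}. Let $\mathcal W=U[W]+O(\cS)$ on $D$. Let $Y'$ be a Lipschitz vector field in the position directions such that $|Y'|+|\dv_XY'|\le N^C$ on $D$ and $\max_j|Y_j'|\la\theta^{5/6}$ on $D\cap\cG'$. If $G$ is dominated by $g$, then
\[
 \Big|\int_DG\,\mathcal W\mu\Big|+\Big|\int_D\dv_X(GY'\mu)\Big|\le\cE(g):=\kappa\|\nabla_Xg\|^2+C_0\Theta\|g\|^2+N^{C_0}\|g\|_\cB^2 .
\]
The constant $C_0$ does not depend on $N$ or $\Theta$.
\end{proposition}

\begin{proof}
Multiply the inequality of Proposition \ref{pro:Hardy} by $\theta^{5/6}(\log N)^C$. Since $\theta^{5/6-3}=\theta^{-1/6}\theta^{-2}$ and $\kappa\ge\theta^{-2}$, its right-hand side becomes
\begin{equation}\label{eq:small}
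 o(\kappa)\|\nabla_Xg\|^2+o(\theta)\|g\|^2+N^C\|g\|^2_\cB .
\end{equation}
By Lemma \ref{lem:good}, and since $\cS\le N^C$ on $D$, this bounds $\int_Dg^2\cS\mu$.

In the second integral, split $G=\chi G+(1-\chi)G$. By the divergence theorem, the first part is $\la\theta^{5/6}\int_{\partial D}\chi g^2\mu$. For the second part we estimate the integrand directly. It vanishes almost everywhere on $\cG$, and elsewhere it is at most $(N^{-1}|\nabla_Xg|^2+N^Cg^2)\mu$. So both parts are bounded by \eqref{eq:small}.

Finally, Lemma \ref{lem:split} gives
\[
 \int_DG\,U[W]\mu=\int_D(GU_0+\nabla_XG\cdot Y)\mu-\int_D\dv_X(GY\mu).
\]
By Lemma \ref{lem:good}, the last integral is of the type just treated. In the other one,
\[
 |GU_0+\nabla_XG\cdot Y|\le\frac\kappa2|\nabla_Xg|^2+C\big(1+|U_0|+\theta^2|Y|^2\big)g^2.
\]
The bracket is at most $N^C$ on $\cB$ and at most $C(\Theta+\theta^{5/6}P)$ elsewhere. The term with $P$ is again bounded by \eqref{eq:small}.
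\end{proof}

\section{Convergence to the kinetic equation}

\subsection{Propagation of chaos}

\begin{proposition}\label{pro:L2}
There are a constant $C_0$ and a function $0\le\widetilde F\le F_N$, symmetric in the particles, with the following properties. Put $h=\widetilde F/\mu$ and $\Theta(t)=\theta e^{2C_0t}$. Then, for $t\le T$,
\begin{equation}\label{eq:L2}
 \|h(t)\|^2\le2e^{\Theta(t)/2},\qquad \int_D(F_N-\widetilde F)(t)\le e^{-\theta/5}.
\end{equation}
Moreover,
\begin{equation}\label{eq:Fisher}
 \kappa\int_0^T\big\|\nabla_X\sqrt{1+h}\big\|^2\dd t\lesssim\theta.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The growth rate.} Let $\bar b_i=b_f(Z_i)$. Then $\partial_t\mu+\dv(\bar b\mu-\ID\nabla\mu)=0$. Since $SO(3)$ has no boundary,
\begin{align*}
 \mathcal A(G)&:=\int_D\nabla G\cdot(b\mu-\ID\nabla\mu)-\int_DG\,\partial_t\mu\\
 &\phantom{:}=\int_D\dv_X(GY'\mu)+\int_DG\,\mathcal W\mu,
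\end{align*}
where
\[
 Y_j'=V_j-\kappa\nabla_x\log f(Z_j),\qquad \mathcal W=-\mu^{-1}\dv\big((b-\bar b)\mu\big).
\]
Let $W(z,z')=-f(z)^{-1}\dv_z(f(z)K(z,x'))$. This kernel has the form \eqref{eq:W}, and its $f$-average in $z$ is zero. Its average in $z'$ is bounded. Hence \eqref{eq:q} shows that $\mathcal W=U[W]+O(\cS)$.

By \eqref{eq:q} and Lemma \ref{lem:good}, the field $Y'$ satisfies the assumptions of Proposition \ref{pro:key}. Thus $|\mathcal A(G)|\le\cE(g)$ whenever $G$ is dominated by $g$. This fixes $C_0$, uniformly in time. For large $N$ we have $\Theta(T)\le m$, so we may choose $\Theta=\Theta(t)$. Let $\cB_t$ be the corresponding set. By its construction, it depends measurably on $t$.

\emph{Step 2. Absorption.} Let $\widetilde F$ solve \eqref{eq:FP} with the right-hand side $-N^{C_0}\one_{\cB_t}\widetilde F$ and the initial datum $F_N(0)$. The weak maximum principle gives $0\le\widetilde F\le F_N$. Let $\eta\in C^2([0,\infty))$ have a bounded second derivative. Testing with $\eta'(h)$ yields
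\begin{equation}\label{eq:identity}
 \frac{\mathrm d}{\mathrm dt}\int_D\eta(h)\mu+\int_D\eta''(h)\,\nabla h\cdot\ID\nabla h\,\mu+N^{C_0}\int_{D\cap\cB_t}h\eta'(h)\mu=\mathcal A\big(h\eta'(h)-\eta(h)\big).
\end{equation}
Take $\eta(h)=h^2$. The argument of $\mathcal A$ is then $h^2$, which is dominated by $h$. The first and the last term of $\cE(h)$ are absorbed by the left-hand side. Hence
\[
 \frac{\mathrm d}{\mathrm dt}\|h\|^2\le C_0\Theta(t)\|h\|^2.
\]
Since $f_0^{\otimes N}(D)\ge1-CN^2d^3\ge1-C/N$, we have $\|h(0)\|^2\le2$. Also $C_0\int_0^t\Theta\le\Theta(t)/2$. This proves the first bound in \eqref{eq:L2}. By the Cauchy--Schwarz inequality, for every set $E$,
\begin{equation}\label{eq:transfer}
 \mu(E)\le2Ne^{-\Theta(t)}\quad\Longrightarrow\quad\int_{D\cap E}\widetilde F(t)\le2\sqrt N\,e^{-\theta/4}.
\end{equation}
With $E=\cB_t$, we see that the absorbed mass is at most $2TN^{C_0+1/2}e^{-\theta/4}\le e^{-\theta/5}$.

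\emph{Step 3. The gradient bound.} Take $\eta(h)=(1+h)\log(1+h)-h$ in \eqref{eq:identity}. Then $\eta,\eta'\ge0$. The function $h\eta'-\eta=h-\log(1+h)$ is dominated by $g=\sqrt{1+h}$. The dissipation is at least $4\kappa\|\nabla_Xg\|^2$. We have $\|g\|^2\le2$, and $N^{C_0}\|g\|^2_{\cB_t}\le1$ by \eqref{eq:transfer}. Integration in time gives \eqref{eq:Fisher}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Normalize $\widetilde F(t)$ to a probability density $\widehat F$, extended by zero outside $D$. By Jensen's inequality and \eqref{eq:L2},
\[
 \int\widehat F\log\frac{\widehat F}\mu\le\log\int\frac{\widehat F^2}\mu\lesssim\theta.
\]
Relative entropy with respect to a product measure is superadditive, and $\widehat F$ is symmetric. Hence the entropy of $\widehat F^{(k)}$ relative to $f^{\otimes k}$ is $O(k\theta/N)$. By Proposition \ref{pro:PDE}, the entropy of $f^{\otimes k}$ relative to $f_*^{\otimes k}$ is $O(k\delta_N^2)$. We conclude by Pinsker's inequality, since $\|F_N-\widehat F\|_{L^1}\le2e^{-\theta/5}$ and $(\theta/N)^{1/2}=N^{-7/16}$.
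\end{proof}

\subsection{Fluctuations}

We use the familiar device of transporting the test function by the adjoint equation. See \cite{WZZ23} for fluctuations in the setting of \cite{JW18}.

\begin{proof}[Proof of Theorem \ref{th:CLT}]
In this proof, $\varphi$ solves \eqref{eq:dual} for $f=f_N$ and the diffusivities $\kappa_N,\kappa_N'$. By Proposition \ref{pro:PDE}, we may assume $\|\varphi(t)\|_{C^2}\le A$. Define
\[
 E_t=\exp\Big(\frac i{\sqrt N}\sum_j\Big(\varphi(t,Z_j)-\int\varphi f\Big)\Big),\qquad \mathsf c(t)=\int_DE_t\widetilde F .
\]
Let $\mathsf q=\nabla\varphi\cdot\ID\nabla\varphi$. Let $W(z,z')=K(z,x')\cdot\nabla\varphi(z)$, which has the form \eqref{eq:W}. Its $f$-average in $z$ is $\mathcal K\varphi(x')$, and $\frac{\mathrm d}{\mathrm dt}\int\varphi f=-\int f\,\mathcal K\varphi$. Thus \eqref{eq:dual} gives
\[
 \partial_tE+b\cdot\nabla E+\dv(\ID\nabla E)=\Big(\frac i{\sqrt N}\,\mathcal W-\frac1N\sum_j\mathsf q(Z_j)\Big)E,
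\]
where, by \eqref{eq:q},
\begin{align*}
 \mathcal W&=\sum_j(b_j-\bar b_j)\cdot\nabla\varphi(Z_j)-\sum_j\Big(\mathcal K\varphi(X_j)-\int f\,\mathcal K\varphi\Big)\\
 &=U[W]+O(\cS).
\end{align*}
Test the equation for $\widetilde F$ with $E$. With $G=hE$ and $Y_j'=\kappa\nabla_x\varphi(Z_j)$, we obtain
\begin{align*}
 \mathsf c'+\mathsf c\int\mathsf qf
 &=\frac i{\sqrt N}\Big(\int_DG\,\mathcal W\mu-\int_D\dv_X(GY'\mu)\Big)\\
 &\quad-\int_D\Big(\frac1N\sum_j\mathsf q(Z_j)-\int\mathsf qf\Big)E\widetilde F-N^{C_0}\int_{D\cap\cB_t}E\widetilde F .
\end{align*}
The function $G$ is dominated by $g=\sqrt{1+h}$. We apply Proposition \ref{pro:key} to the present kernel $W$, with $\Theta=\Theta(t)$. Its exceptional set is negligible by \eqref{eq:transfer}. By \eqref{eq:Fisher}, the first line on the right is therefore $O(\theta/\sqrt N)$ in $L^1(0,T)$.

By Hoeffding's inequality, the bracket in the second line is $O(\sqrt{\theta/N})$ outside a set of $\mu$-measure $e^{-\Theta(t)}$. We use \eqref{eq:transfer} on this set and on $\cB_t$. Altogether, the right-hand side is $O(N^{-3/8})$ in $L^1(0,T)$.

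By Taylor expansion, $\mathsf c(0)=\exp(-\frac12\operatorname{Var}_{f_0}\varphi(0))+O(N^{-1/2})$. Solving the differential equation and using \eqref{eq:L2}, we find
\[
 \int_DE_TF_N(T)=\exp\Big(-\frac12\operatorname{Var}_{f_0}\varphi(0)-\int_0^T\!\!\int\mathsf qf\Big)+O(N^{-3/8}).
\]
By Proposition \ref{pro:PDE}, the exponent converges to $-1/2$ times the stated variance. The same holds for every real multiple of $\varphi_T$. L\'evy's continuity theorem concludes the proof.
\end{proof}

\subsection{Instability of the well-mixed suspension}

The dispersion relation below is that of \cite{KS89}. Theorem \ref{th:CLT} allows us to transfer it to the particles.

\begin{proof}[Proof of Theorem \ref{th:instability}]
Here $f_N=f_*=1$ and $v=0$. Consider \eqref{eq:dual} for $\varphi=\exp(i\mathbf k\cdot x)\psi(t,p)$. The field \eqref{eq:Jeffery} has divergence $-3\beta_0\,p\cdot\mathsf Ep$ on the sphere. Moreover, $\int\Psi(x)\exp(i\mathbf k\cdot x)\dd x=e/|\mathbf k|^2$, because $\mathbf k\cdot e=0$. Integrating by parts in $\mathcal K\varphi$, we obtain $\partial_t\psi+\mathcal L\psi=0$, where
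\[
 \mathcal L\psi=ic\varsigma\psi-\frac{3i\beta_0}{|\mathbf k|}\int_{\mathbb S^2}\varsigma\psi\dd p.
\]
Apply Theorem \ref{th:CLT} to the linear combinations of $\cos(\mathbf k\cdot x)$ and $\sin(\mathbf k\cdot x)$. This gives convergence to a circular Gaussian with variance $S(T)=\|\exp(T\mathcal L)1\|^2_{L^2(\mathbb S^2)}$.

The operator $\mathcal L$ is a bounded rank one perturbation of $ic\varsigma$, and the law of $\varsigma$ is symmetric. Hence, for $\operatorname{Re}w>0$, the operator $w-\mathcal L$ is invertible if and only if $\mathcal D(w)\ne1$. In that case,
\[
 (w-\mathcal L)^{-1}1=\frac1{(1-\mathcal D(w))(w-ic\varsigma)}.
\]
Taking imaginary parts shows that $\mathcal D(w)=1$ forces $w^2$, and hence $w$, to be real. On $(0,\infty)$ we have $\mathcal D'<0$ and $\mathcal D(\infty)=0$. By the assumption on $\mathbf k$, we also have $\mathcal D(0+)=3\beta_0/(c|\mathbf k|)>1$. So there is exactly one root $\lambda$ in the right half-plane, and it is simple. The contour integral for the exponential now gives
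\[
 \exp(T\mathcal L)1=\frac{\exp(\lambda T)}{|\mathcal D'(\lambda)|\,(\lambda-ic\varsigma)}+O\big(\exp(\lambda T/2)\big)\qquad\text{in }L^2(\mathbb S^2).\qedhere
\]
\end{proof}

\section{Well-posedness of the kinetic equation}

\begin{proposition}\label{pro:PDE}
For every smooth, positive probability density $f_0$ and all $\kappa,\kappa'\in[0,1]$, equation \eqref{eq:KS} has a unique smooth, positive solution for a short time. Under \ref{A2} and \ref{A3}, and for large $N$, the solution $f_N$ exists on $[0,T]$ and
\[
 \sup_{t\le T}\big(\|f_N-f_*\|_{C^2}+\|\varphi_N-\varphi_*\|_{C^2}\big)\le C\delta_N.
\]
Here $\varphi_N$ and $\varphi_*$ are the corresponding solutions of \eqref{eq:dual} with the same smooth final datum.
\end{proposition}

\begin{proof}
The fields $\partial_\alpha$ are divergence free and commute with $\Delta_x$ and $\Delta_Q$. Thus the diffusion has a favorable sign in every $H^k$ energy estimate. Convolution with $\Psi$ gains two derivatives, so $f\mapsto b_f-b_0$ is linear and bounded from $H^k(\cZ)$ to $H^{k+1}(\cZ)$. Since $\cZ$ has dimension six, $H^6\subset C^2$. For $k\ge6$, the usual commutator estimates give
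\[
 \frac{\mathrm d}{\mathrm dt}\|f\|_{H^k}\le C_k(1+\|f\|_{H^6})\|f\|_{H^k},
\]
uniformly in the diffusivities. The standard iteration then yields a unique smooth solution, which continues as long as its $H^6$ norm is bounded. It is positive by the maximum principle.

The difference $g=f_N-f_*$ solves
\[
 \partial_tg+\dv(b_{f_N}g-\ID_N\nabla g)=\dv\big((\ID_N-\ID_*)\nabla f_*-(b_{f_N}-b_{f_*})f_*\big),\qquad g(0)=0.
\]
Therefore
\[
 \frac{\mathrm d}{\mathrm dt}\|g\|_{H^6}\le C(1+\|g\|_{H^6})\|g\|_{H^6}+C\delta_N,
\]
where $C$ depends on $\sup_t\|f_*\|_{H^8}$. For small $\delta_N$, Gronwall's inequality gives $\|g\|_{H^6}\le C\delta_N$, and $f_N$ extends to $[0,T]$.

Equation \eqref{eq:dual} is linear. The operator $\mathcal K$ is bounded on $H^k$ for $k\ge6$ and depends linearly on $f\in H^k$. The same energy estimate, backward in time, gives existence and the bound for $\varphi_N-\varphi_*$.
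\end{proof}

\end{document}
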